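\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\bP}{\mathbf{P}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Fp}{\overline{\mathbf{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fr}{Fr}

\subjclass[2020]{14M10, 14M07, 14J60}

\begin{document}

\title{Contact lines and Hartshorne's Conjecture up to quartic degree}
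\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Hartshorne's Conjecture predicts that a smooth subvariety of $\bP^n$ whose dimension exceeds twice its codimension is a complete intersection~\cite{Har}. Erman, Sam and Snowden~\cite[Theorem~1.1]{ESS} proved a high-dimensional case over every field, allowing singularities in codimension at least some ineffective function $N(c,e)$ of the codimension and the degree. We show that in characteristic zero the fourth root of the degree is enough. The singular locus of $X$ means its non-smooth locus; as in~\cite{ESS}, it has codimension $\dim X+1$ when it is empty.

\begin{theorem}\label{thm:main}
Let $X\subseteq\bP^n_\bk$ be an equidimensional closed subscheme of codimension $c$ and degree $e$ whose singular locus has codimension at least $N(c,e)$ in $X$. Then $X$ is a complete intersection in each of the following cases:
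\begin{enumerate}
\item $N(c,e)=10^4c^4e^{1/4}$, and $\bk$ has characteristic zero or $c=2$;
\item $N(c,e)=10^4c^4e^{1/2}$, and $\bk$ is arbitrary;
\item $N(c,e)=9c+2\cdot10^5e^{1/4}(\log_2e)^4$, and $\bk$ has characteristic zero.
\end{enumerate}
\end{theorem}

The proof also gives a criterion that applies to varieties of general type.

\begin{theorem}\label{thm:equations}
Let $X\subseteq\bP^n_\bC$ be smooth of codimension $c$ and dimension $m\ge10^4c^4$, and let $d\le m^2/(10^3c^8)$. If $X$ is cut out scheme-theoretically by forms of degree at most $d$, or if $\omega_X\cong\cO_X(d-n-1)$, then $X$ is a complete intersection.
\end{theorem}

Earlier bounds are most easily compared for a smooth variety of dimension $m$ and fixed codimension. Over $\bC$, Hartshorne's theorem~\cite[Theorem~3.3]{Har} was made effective by Barth and Van de Ven~\cite{Bar}, for $e$ up to order $m^{1/2}$. Bertram, Ein and Lazarsfeld~\cite{BEL} treated $e\le n/2c$, and more generally equations of degree at most $n/2c$; see also Park~\cite{Park}. Huneke~\cite{Hun} gave criteria in every characteristic. Recently Fedorov~\cite{Fed} proved the Barth--Ionescu Conjecture over any algebraically closed field: $e\le m-1$ suffices, with one exception. For $c=2$, the work of Ran~\cite{Ran}, Ballico--Chiantini~\cite{BC} and Holme--Schneider~\cite{HS} reaches degrees of order $m^2$. Theorem~\ref{thm:main} reaches order $m^4$ in every codimension in characteristic zero, and order $m^2$ over every field. Theorem~\ref{thm:equations} makes the bound of~\cite{BEL} on the equations quadratic.

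We compare two estimates for the instability of the normal bundle. Let $\nu_2$ be its second largest Harder--Narasimhan slope, so that $e$ has order at least $\nu_2^2$. Positivity of Schur classes limits the extra instability on any subvariety of dimension $m/2$ to order $\nu_2/m$. On the other hand, if a destabilizing section has a zero, then differentiating it along lines through a fixed point produces such a subvariety with extra instability of order $m$. So a counterexample has $\nu_2$ of order at least $m^2$. The argument is shortest for $c=2$, in Step~4 of the proof of Theorem~\ref{thm:slopes}.

Several ingredients have close precedents. Counting lines through a point by Chern classes is Ran's method~\cite{Ran}, and~\cite{HS} combines positivity of Segre classes with the Schwarzenberger conditions. Our tangent space computation adapts the general projection theorem of Gruson and Peskine~\cite{GP,Ran2}. Factoring the Chern polynomial of the normal bundle and then finding the equations one at a time is also the plan of~\cite{Fed}, and Lemma~\ref{lem:faltings} is a variant of a theorem of Faltings~\cite{Fal}. Siu's preprint~\cite{Siu}, which also differentiates a destabilizing section, announces that unstable rank two bundles on $\bP^n_\bC$ split for $n\ge6$. That would replace part of Step~4 over $\bC$; we do not use it.

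\begin{remark}
We do not remove the dependence on $e$, as Hartshorne's Conjecture would require. In positive characteristic with $c\ge3$ we obtain only the exponent $1/2$, because Steps~2 and~3 below use separability. The constants are not optimized.
\end{remark}

\section{Setup and Background}

A scheme is \textbf{equidimensional} if all associated primes of its homogeneous ideal have the same codimension. Subvarieties are closed and integral. Except in Lemma~\ref{lem:codim} and in the final two proofs, $\bk$ is $\bC$ or $\Fp$, and $X\subseteq\bP^n$ is smooth of dimension $m$, codimension $c\ge2$ and degree $e$, where
\begin{equation}\label{eq:standing}
m\ge10^4c^4,\qquad e\le m^{2c},\qquad\text{and}\quad e\le m^4\ \text{ if }\bk=\Fp.
\end{equation}
We use these inequalities freely; for instance, they give $e<2^{\lfloor m/c\rfloor}$. Write $h$ for the hyperplane class and $\cN$ for the normal bundle. Then $\cN(-1)$ is globally generated and $c_c(\cN)=eh^c$.

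\begin{lemma}\label{lem:polar}
\leavevmode
\begin{enumerate}
\item Let $G$ be a vector bundle on a subvariety $V\subseteq X$. If $G\otimes\Sym^i\Omega_X$ has a nonzero section on $V$, then $G(-i)$ has a nonzero section on a subvariety of dimension at least $\dim V-c$.
\item If $0<ic<m$ and $t<i$, then $H^0(X,\Omega^i_X(t))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), choose $x\in V$ and $v\in T_xX$ on which the section is nonzero, and extend $v$ to a global section $\partial$ of $T_{\bP^n}(-1)$. The image of $\partial$ in $\cN(-1)$ vanishes on a subvariety $W\subseteq V$ through $x$ of codimension at most $c$. On $W$ we can evaluate our section on $\partial$. For (b), the same argument with $i$ vectors would give a nonzero section of $\cO(t-i)$ on a subvariety of positive dimension.
\end{proof}

\begin{lemma}\label{lem:barth}
The variety $X$ is simply connected, $\Pic X=\bZ h$, and $H^1(X,\cO_X(t))=0$ for $t<0$. If $E$ is a vector bundle of rank at most $c$, then $c_i(E)=\epsilon_ih^i$ in $\ell$-adic cohomology, with $\epsilon_i\in\bZ$.
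\end{lemma}

\begin{proof}
Simple connectivity is due to Barth--Larsen and Fulton--Hansen; see~\cite[Chapter~3]{Laz}. If $\iota$ is the inclusion of $X$, then $\iota^*\iota_*$ is multiplication by $eh^c$. The hard Lefschetz theorem therefore gives Barth's theorem $H^{2i}(X,\bQ_\ell)=\bQ_\ell h^i$ for $2i\le m-c$. So $c_i(E)=\epsilon_ih^i$. The intersection numbers $e\epsilon_i$ and $e\epsilon_i^{\lfloor m/c\rfloor}$ are integers, whence $\epsilon_i\in\bZ$.

By simple connectivity, $\Pic X$ has no torsion prime to the characteristic, so it is finitely generated, of rank one. A line bundle of order $p$ would give a nonzero global $1$-form, contrary to Lemma~\ref{lem:polar}. So $\Pic X\cong\bZ$, and $h$ is a generator because $e<2^m$.

Over $\bC$ the vanishing is Kodaira's. Over $\Fp$, the cokernel of $\cO_X\to\Fr_*\cO_X$ embeds in $\Fr_*\Omega_X$. So for $t<0$, Lemma~\ref{lem:polar} shows that $H^1(\cO_X(t))$ injects into $H^1(\cO_X(p^at))$, which vanishes for large $a$.
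\end{proof}

Let $E$ be a vector bundle of rank $r\le c$. Its \textbf{Chern roots} are the algebraic integers $x_1,\dots,x_r$ with $\prod(1+x_it)=\sum\epsilon_it^i$. Its \textbf{slopes} $\nu_1\ge\dots\ge\nu_r$ are those of its Harder--Narasimhan factors, repeated according to rank and normalized so that $\cO(1)$ has slope $1$. Put $M_k=\nu_1+\dots+\nu_k$. A \textbf{break} is an index $k<r$ with $\nu_k>\nu_{k+1}$. We call $E$ \textbf{triangular} if its Harder--Narasimhan filtration consists of subbundles and every factor is a direct sum of line bundles.

At a break, the filtration has a term $F_k$ of rank $k$, whose determinant gives a nonzero section $\sigma_k$ of $(\bigwedge^kE)(-M_k)$. It is nowhere zero exactly when $F_k$ is a subbundle. Its values lie in the cone of decomposable vectors, which has dimension
\[
\rho=k(r-k)+1\le c^2/2.
\]
Choose $\rho$ linear forms with no nontrivial common zero on this cone. They give, locally, $\rho$ functions that have the same zeros as $\sigma_k$ and the same order of vanishing along every formal arc in $X$.

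\begin{lemma}\label{lem:bogomolov}
We have $\sum x_i^2\le\sum\nu_i^2$. If $E$ is semistable and all its Chern roots equal an integer $d$, then $E\cong\cO(d)^r$. The same statements hold for rank two bundles on $\bP^n$.
\end{lemma}

\begin{proof}
Over $\Fp$, we first show that the Harder--Narasimhan factors of $E$ are strongly semistable. This is true of $E'=\Fr^{a*}E$ for some $a$~\cite[Theorem~2.7]{Lan}; take $a$ minimal. If $a>0$, then by Cartier descent some term $F$ of the filtration of $E'$ is not preserved by the canonical connection. We get a nonzero map $F\otimes(E'/F)^\vee\to\Omega_X$. Outside codimension two, its source is filtered by semistable sheaves of positive slope~\cite[Theorem~6.1]{Lan}. So its image has positive degree and rank at most $c^2/4$. The determinant of the image contradicts Lemma~\ref{lem:polar}(b).

The inequality is now the sum of Bogomolov's inequalities for the factors; see~\cite[Theorem~3.2]{Lan} for characteristic $p$.

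For the second statement, assume $d=0$. Over $\bC$, the bundle $E$ is an iterated extension of stable bundles with vanishing Chern classes~\cite[Theorem~2]{Sim}. These are unitary flat by Donaldson--Uhlenbeck--Yau, so $E$ is trivial because $X$ is simply connected. Over $\Fp$, the bundles $\Fr^{a*}E$ form a bounded family~\cite[Theorem~4.2]{Lan} and are defined over one finite field, so two of them are isomorphic. By~\cite{LS}, some $\Fr^{a*}E$ becomes trivial on a finite \'etale cover, and hence is trivial. As $H^0(\Omega_X)=0$, a trivial bundle has only the trivial connection. Cartier descent then shows that $E$ is trivial. These arguments apply equally on $\bP^n$.
\end{proof}

\begin{lemma}\label{lem:faltings}
If $\cN$ is triangular, then $X$ is a complete intersection.
\end{lemma}

\begin{proof}
Filter $\cN^\vee$ by subbundles with successive quotients $\cO(-d_1),\dots,\cO(-d_c)$, where $1\le d_1\le\dots\le d_c$. Note that $e=\prod d_i$. Suppose we have forms of degrees $d_1,\dots,d_s$ that vanish on $X$ and whose differentials span the $s$th subbundle. They define a complete intersection $Y$ that is smooth along $X$. Every subvariety of $\bP^n$ of dimension at least $c$ meets $X$, so $Y$ is integral and normal. If $s=c$, then $Y=X$.

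Otherwise, let $\cI$ be the ideal sheaf of $X$ in $Y$ and put $d=d_{s+1}$. The next step of the filtration is a section of $(\cI/\cI^2)(d)$. For $i\ge2$, the bundle $(\cI^i/\cI^{i+1})(d)$ is filtered by negative line bundles, so its $H^1$ vanishes. The section therefore lifts to a section $\theta$ of $\cO(d)$ on the formal completion $\mathfrak Y$ of $Y$ along $X$. As $t\to\infty$,
\[
h^0(\mathfrak Y,\cO(t))\le\sum_{b_{s+1},\dots,b_c\ge0}h^0\Bigl(X,\cO\bigl(t-\textstyle\sum b_id_i\bigr)\Bigr)\sim\frac{e}{d_{s+1}\cdots d_c}\,\frac{t^{n-s}}{(n-s)!}\sim h^0(Y,\cO(t)).
\]
Hence $1$ and $\theta$ are linearly dependent over the coordinate ring of $Y$. Thus $\theta$ is a rational section of $\cO_Y(d)$ that is regular along $X$. Its polar divisor misses $X$, so it is empty. Therefore $\theta$ is given by a form of degree $d$, and we continue by induction.
\end{proof}

Put $L=(m-c)/2$ over $\bC$ and $L=m/(1+\log_2e)$ over $\Fp$. By \eqref{eq:standing},
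\begin{equation}\label{eq:L}
L\ge16(4c^3+1)\qquad\text{and}\qquad2^{\lfloor L/3\rfloor}>(24e)^c.
\end{equation}
The next lemma combines the Schwarzenberger conditions with the estimate behind P\'olya's theorem on integer-valued entire functions.

\begin{lemma}\label{lem:polya}
Suppose that $|x_i|\le6e$ for all $i$, and that $\prod(t-x_i)=P_1P_2$ with $P_1,P_2\in\bZ[t]$ monic and coprime. If all roots of $P_1$ lie within $L/16$ of one integer $a$, then they are integers. If $E$ extends to $\bP^n$, we may take $L=(m-c)/2$ in every characteristic.
\end{lemma}

\begin{proof}
Write $\psi=\sum_i(1+u)^{x_i}=\sum_l\psi_lu^l$, so that $\psi_l=\sum_i\binom{x_i}{l}$. We claim that $\psi_l\in\bZ$ for $l\le L$. With $u=[\cO(1)]-1$, the algebraic or topological Grothendieck ring of $\bP^l$ is $\bZ[u]/(u^{l+1})$, and a bundle on $\bP^l$ with Chern roots $x_i$ has class $\psi$. This proves the claim if $E$ extends. Over $\bC$, Larsen's theorem says that the pair $(\bP^n,X)$ is $(m-c+1)$-connected~\cite[\S3.2]{Laz}. So a linear $\bP^l$ with $l\le L$ can be homotoped into $X$, and we pull back $E$.

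Over $\Fp$, write $[\cO_X]=u^c\phi$ with $\phi\in\bZ[u]$ and $\phi(0)=e$. By Riemann--Roch, $[\iota_*E^{\otimes j}]=u^c\phi\psi^j$, so $\phi\psi^j$ is integral modulo $u^{m+1}$ for every $j$. Let $\psi_l$ be the first coefficient that is not an integer. Subtracting the earlier terms from $\psi$, we find that $e\psi_l^{\lfloor m/l\rfloor}\in\bZ$. Thus $2^{\lfloor m/l\rfloor}\le e$, and $l>L$.

By the claim, $\sum_if(x_i)\in\bZ$ for every integer-valued polynomial $f$ of degree at most $L$. Let $l=\lfloor L/3\rfloor$. For $|z|\le L/16\le l/5$ we have
\[
\left|\binom{z+l}{2l+1}\right|\le\frac{l!^2}{(2l+1)!}\,|z|\prod_{i=1}^l\Bigl(1+\frac{|z|^2}{i^2}\Bigr)\le4^{-l}\exp(\pi|z|)\le2^{-l}.
\]
Take $f=t^jP_2(t)\binom{t-a+l}{2l+1}$ with $0\le j<\deg P_1$. Then $|\sum f(x_i)|\le(24e)^c2^{-l}<1$, so these sums vanish. By Vandermonde, $\binom{x-a+l}{2l+1}=0$ for every root $x$ of $P_1$.
\end{proof}

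We turn to positivity. The following maximum principle imitates Ahlfors's proof of the Schwarz lemma.

\begin{lemma}\label{lem:schwarz}
Let $T_{k,l}$ be the value of the Schur polynomial $s_{(l^k)}$ at a point of $\bC^r$. Suppose that $T_{k,l}>0$ for $0\le k\le r$ and $0\le l\le\Lambda+1$. Put $u_{k,l}=T_{k+1,l}T_{k-1,l}/T_{k,l}^2$ for $0<k<r$, and $u_{0,l}=u_{r,l}=0$. Then $u_{k,l}\le256r^2/(27\Lambda^2)$ for $\Lambda/4\le l\le\Lambda/2$.
\end{lemma}

\begin{proof}
The Desnanot--Jacobi identity, applied to the Jacobi--Trudi determinants, gives
\begin{equation}\label{eq:Q}
1-u_{k,l}=T_{k,l+1}T_{k,l-1}/T_{k,l}^2\qquad(1\le l\le\Lambda).
\end{equation}
Put $v_{k,l}=-\log(1-u_{k,l})\ge u_{k,l}$. For $0<k<r$ and $0<l<\Lambda$, it follows that
\begin{equation}\label{eq:Y}
2v_{k,l}-v_{k+1,l}-v_{k-1,l}=\log u_{k,l+1}+\log u_{k,l-1}-2\log u_{k,l}.
\end{equation}
Let $w_k=k(r-k)$ and $\omega_l=l(\Lambda-l)$. Choose $(k,l)$ in this range so that $\omega_l^2v_{k,l}/w_k$ takes its maximum $\mu$, and write $v=v_{k,l}$. Then the left side of \eqref{eq:Y} is at least $2v/w_k$.

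If $l$ is $1$ or $\Lambda-1$, the right side is at most $-2\log(1-\exp(-v))$. This forces $v\le w_k$, so $\mu\le\Lambda^2$. Otherwise, note that $\log u$ is an increasing concave function of $\log v$, with derivative $v/(\exp v-1)\le1$. Since $v_{k,l\pm1}\le v\omega_l^2/\omega_{l\pm1}^2$, the right side is at most
\[
2\log\frac{\omega_l^2}{\omega_{l+1}\omega_{l-1}}\le\frac83\Bigl(\frac1{l^2}+\frac1{(\Lambda-l)^2}\Bigr).
\]
In both cases $\mu\le\frac43\Lambda^2$. To finish, use $w_k\le r^2/4$, and $\omega_l\ge3\Lambda^2/16$ in the stated range.
\end{proof}

The matrix in the next proof is the one from Rutishauser's quotient-difference algorithm.

\begin{proposition}\label{prop:jacobi}
Let $E$ be a quotient bundle of $\cN$ of rank $r$. There are real numbers $D_1,\dots,D_r>1-1/c$ and $\alpha\ge0$ with the following properties, where $S_k=D_1+\dots+D_k$.
\begin{enumerate}
\item If $(\bigwedge^kE)(-b)$ has a nonzero section on a subvariety of dimension at least $m/2$, then $b\le S_k$.
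\item $\sum D_i=\sum x_i$, $\sum D_i^2=\sum x_i^2+\alpha^2$, $\prod D_i\le\prod x_i$, and $|x_i|\le6e$.
\item $\sum_i(D_i-\nu_i)^2+2\sum_{k<r}(\nu_k-\nu_{k+1})(S_k-M_k)\le\alpha^2$, and every term is nonnegative. In particular $S_k-M_k\le\sqrt c\,\alpha$.
\item $\alpha\le8c^{5/2}\nu_2/m$, and $\alpha=0$ if $r=1$.
\item Each connected component of the union of the closed discs of radius $2\alpha$ about the $\nu_i$ contains equally many Chern roots and slopes, counted with multiplicity.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\eta=1-1/c$, and evaluate Schur polynomials at the numbers $x_i-\eta$. Let $\pi$ be the projection from the Grassmann bundle of rank $k$ quotients $Q$ of $E$. Let $\gamma_1$ and $\gamma_k$ be the first and top Chern classes of the formal twist $Q(-\eta)$. The Gysin formula~\cite[\S14.2]{Ful} reads
\[
\pi_*\gamma_k^{l+r-k}=T_{k,l}h^{kl},\qquad\pi_*(\gamma_1\gamma_k^{l+r-k})=s_{(l+1,l^{k-1})}h^{kl+1}.
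\]
We have $\gamma_k=\sum_i(h/c)^ic_{k-i}(Q(-1))$, and $Q(-1)$ is globally generated. So every monomial in $h$ and its Chern classes is nonnegative on effective cycles~\cite[Example~12.1.7]{Ful}. The term $(h/c)^{kl}c_k(Q(-1))^{r-k}$ shows that $T_{k,l}>0$ for $kl\le m$. A section as in (a) gives an effective divisor of class $\gamma_1-(b-k\eta)h$ on the Grassmann bundle over the subvariety. Hence
\begin{equation}\label{eq:instability}
b-k\eta\le s_{(l+1,l^{k-1})}/T_{k,l}\qquad\text{whenever }kl+1\le m/2.
\end{equation}

Let $\Lambda=\lfloor m/c\rfloor-1$ and $j=\lceil\Lambda/4\rceil$. Lemma~\ref{lem:schwarz} gives $u_{k,l}\le u_0:=10c^4/m^2$ for $j\le l\le j+r$. The linear functional $t^i\mapsto s_{(j+1+i)}$ kills the multiples of $P=\prod(t-x_i+\eta)$. By Jacobi--Trudi, its Hankel determinant of size $k\le r$ is $(-1)^{\binom k2}T_{k,j+k}\ne0$. So it has monic orthogonal polynomials $p_0,\dots,p_r$, and $p_r=P$. Write $l=j+k$ and $R_{k,i}=T_{k,i+1}/T_{k,i}$. The determinantal formulas for orthogonal polynomials give
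\begin{gather*}
p_k=t^k-\frac{s_{(l+1,l^{k-1})}}{T_{k,l}}\,t^{k-1}+\cdots,\qquad p_k(0)=(-1)^kR_{k,l},\\
p_{k+1}=(t-D'_{k+1})p_k+a_k^2p_{k-1},\qquad a_k^2=T_{k+1,l+1}T_{k-1,l-1}/T_{k,l}^2,
\end{gather*}
with $D'_k$ real, $a_k>0$ and $p_1=t-D_1'$. Define $D_k=D'_k+\eta$ and $\alpha^2=2\sum_{k<r}a_k^2$. Comparing the coefficients of $t^{k-1}$, we see that \eqref{eq:instability} is (a).

Put $q_k=R_{k,l}/R_{k-1,l-1}>0$. Setting $t=0$ gives $D'_1=q_1$ and $D'_{k+1}=q_{k+1}-a_k^2/q_k$. By \eqref{eq:Q} we have $R_{k,i}=(1-u_{k,i})R_{k,i-1}$, and therefore
\[
\frac{a_k^2}{q_kq_{k+1}}=\frac{u_{k,l}}{1-u_{k+1,l+1}},\qquad
\frac{a_k^2}{q_{k+1}^2}=\frac{u_{k,l-1}(1-u_{k,l})^2}{(1-u_{k+1,l})(1-u_{k+1,l+1})^2}.
\]
Both quantities are at most $2u_0$. Thus every $D'_k$ is positive, and
\begin{equation}\label{eq:offdiag}
a_k\le(5c^2/m)D_{k+1}.
\end{equation}

The $x_i$ are the eigenvalues of the tridiagonal matrix $J$ with diagonal entries $D_k$, superdiagonal entries $a_k$ and subdiagonal entries $-a_k$. Computing the traces of $J$ and $J^2$ and expanding $\det J$ gives the first three assertions of (b). For $E=\cN$ we have $\det J=e$, so $D_k\le3e$ and $|x_i|\le\|J\|\le6e$. The Chern roots of a quotient bundle are among those of $\cN$, so (b) holds in general.

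Summation by parts gives
\begin{equation}\label{eq:abel}
\sum D_i^2-\sum\nu_i^2=\sum(D_i-\nu_i)^2+2\sum_{k<r}(\nu_k-\nu_{k+1})(S_k-M_k).
\end{equation}
At a break, $S_k\ge M_k$ by (a). So (c) follows from (b) and Lemma~\ref{lem:bogomolov}. By (c) and \eqref{eq:offdiag}, $\alpha\le\sqrt{2c}\,(5c^2/m)(\nu_2+\alpha)$, which gives (d). Finally, $J$ differs from the diagonal matrix of slopes by a matrix of norm at most $2\alpha$. Along the segment joining them, the eigenvalues move continuously and stay in the union of the discs. This proves (e).
\end{proof}

The last lemma is needed only for Theorem~\ref{thm:main}(c), and does not assume \eqref{eq:standing}.

\begin{lemma}\label{lem:codim}
Let $X\subseteq\bP^n_\bC$ be smooth and nondegenerate, of dimension $m$, codimension $c$ and degree $e$. If $s\ge2$ is an integer with $(s+1)c\le m$, then $e\ge(1+\lfloor c/s\rfloor)^{s/2}$.
\end{lemma}

\begin{proof}
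By Barth--Larsen, the Chern classes of $\cN(-1)$ are integer multiples of powers of $h$. Let $y_i$ be its Chern roots. By global generation, $s_\lambda(y)$ is a nonnegative integer for $|\lambda|\le m$. By the theorems of Zak and Fulton--Hansen, the tangent spaces of $X$ cover $\bP^n$~\cite[\S3.4]{Laz}. So a general vector of $\bC^{n+1}$ gives a section of $\cN(-1)$ that has a zero, and $\prod y_i\ge1$.

Put $l=s+1$. If $\lambda\subseteq(l^c)$ has complement $\lambda^*$ in this rectangle, then $s_\lambda(y)s_{\lambda^*}(y)\ge s_{(l^c)}(y)\ge1$, so $s_\lambda(y)\ge1$. The dual Cauchy identity gives
\[
e^l=\prod(1+y_i)^l=\sum_{\lambda\subseteq(l^c)}s_\lambda(y)\,s_{\lambda'}(1^l).
\]
For $\lambda'=\lfloor c/s\rfloor\cdot(s,s-1,\dots,0)$, Weyl's formula gives $s_{\lambda'}(1^l)=(1+\lfloor c/s\rfloor)^{ls/2}$.
\end{proof}

\section{Proof of the main result}

\begin{theorem}\label{thm:slopes}
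Assume \eqref{eq:standing}, and let $\nu_2$ be the second slope of $\cN$. Then $X$ is a complete intersection if either
\begin{enumerate}
\item $\nu_2\le m/(25c^3)$; or
\item $\nu_2\le m^2/(10^3c^8)$, and $\bk=\bC$ or $c=2$.
\end{enumerate}
\end{theorem}

In the next two lemmas $E$ is a quotient bundle of $\cN$, with the notation of Proposition~\ref{prop:jacobi}. Write $x_I=\sum_{i\in I}x_i$. We call a break $k$ \textbf{good} if there is a $k$-element set $I$ such that $x_I$ is an integer, $x_I\ge M_k$, and $x_I>M_k$ unless $F_k$ is a subbundle. If $F_k$ is a subbundle then $k$ is good, since the Chern roots of $F_k$ are among those of $E$.

\begin{lemma}\label{lem:onestep}
If $k$ is a break with $S_k-M_k<1$, then $F_k$ is a subbundle.
\end{lemma}

\begin{proof}
Otherwise $\sigma_k$ vanishes on a subvariety $V$ of codimension at most $c^2/2$. Let $i\ge1$ be its order of vanishing at a general point of $V$. Its $i$-jet is a nonzero section of $(\bigwedge^kE)(-M_k)\otimes\Sym^i\Omega_X$ on $V$. Lemma~\ref{lem:polar}(a) and Proposition~\ref{prop:jacobi}(a) give $M_k+i\le S_k$, a contradiction.
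\end{proof}

\begin{lemma}\label{lem:good}
If every break of $E$ is good and $4c^3\alpha+1\le L/16$, then $E$ is triangular.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:jacobi}(e), we can number the roots so that $|x_i-\nu_i|\le\delta:=4c\alpha$. Cut $\{1,\dots,r\}$ into blocks at the breaks with $\nu_k-\nu_{k+1}>c\delta$. At such a break, every $k$-element set $I\ne\{1,\dots,k\}$ has $\operatorname{Re}x_I<M_k$. So $x_1+\dots+x_k$ is an integer, and no other $k$-element set has this sum. Thus the Galois group of $\bQ$ permutes $x_1,\dots,x_k$. Each block therefore gives a factor of $\prod(t-x_i)$ in $\bZ[t]$. It is coprime to the other factors, and its roots lie within $c^2\delta+1$ of an integer. By Lemma~\ref{lem:polya}, all the $x_i$ are integers.

Renumber so that $x_1\ge\dots\ge x_r$. By goodness, $x_1+\dots+x_k\ge M_k$ at every break. The identity \eqref{eq:abel}, with $x_i$ in place of $D_i$, and Lemma~\ref{lem:bogomolov} now give $x_i=\nu_i$ for all $i$. Hence no $x_I$ exceeds $M_k$, and every $F_k$ is a subbundle. Each Harder--Narasimhan factor has real Chern roots and satisfies Bogomolov's inequality, so its roots are all equal. Apply Lemma~\ref{lem:bogomolov} once more.
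\end{proof}

We will differentiate along lines as follows. Fix $z\in\bk^{n+1}$ and a reduced closed subset $V\subseteq X$. The formula $(x,t)\mapsto x+tz$ maps a neighborhood of the zero section in the total space of $\cO_V(1)$ to $\bP^n$, and $(t^j)/(t^{j+1})\cong\cO_V(-j)$. So if a section of a bundle $G$ pulls back to zero modulo $t^j$, then its \textbf{coefficient of $t^j$} is a section of $G(-j)$ on $V$. For $G$ defined only on $X$, this makes sense provided that $x+tz$ lies in $X$ modulo $t^{j+1}$ for all $x\in V$.

\begin{proof}[Proof of Theorem~\ref{thm:slopes}]
Put $K=\lfloor m/(40c^3)\rfloor$.

\medskip\noindent\emph{Step 1: the small slopes.}
Among the terms of the Harder--Narasimhan filtration of $\cN$ that are subbundles and have all slopes greater than $2K$, let $\cN'$ be the largest; it may be $0$ or $\cN$. We show that $E=\cN/\cN'$ is triangular. We may assume $E\ne0$, so $E$ has a slope that is at most $2K$.

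Suppose that $E$ has a slope greater than $4K$, and put $\theta=\max(\nu_2(E),4K)$. Under either hypothesis, $\theta<m^2/(64c^6)$. The slopes of $E$ descend from at least $\theta$ to at most $2K\le\theta/2$. So $E$ has a break $k$ with $\nu_k>2K$ and $\nu_k-\nu_{k+1}\ge\theta/2c$. Proposition~\ref{prop:jacobi}(c,d) gives
\[
S_k-M_k\le c\alpha^2/\theta\le64c^6\theta/m^2<1.
\]
By Lemma~\ref{lem:onestep}, this contradicts the maximality of $\cN'$. So all slopes of $E$ are at most $4K$, and $\sqrt c\,\alpha\le32c^3K/m<1$. Lemmas~\ref{lem:onestep} and~\ref{lem:good}, together with \eqref{eq:L}, show that $E$ is triangular.

If $\cN'$ has rank at most one, then $\cN$ is triangular and we are done by Lemma~\ref{lem:faltings}. This covers case (a). From now on we assume (b), with $\cN'\ne0$, and the symbols $\alpha,S_k,M_k,\sigma_k$ refer to $\cN$. Thus
\begin{equation}\label{eq:alpha}
\alpha\le m/(125c^{11/2}).
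\end{equation}
In Steps~2 and~3 we take $\bk=\bC$.

\medskip\noindent\emph{Step 2: lines of high contact.}
The Chern roots of $\cN/\cN'$ equal its slopes. So by Proposition~\ref{prop:jacobi}(e), each Chern root of $\cN'$ is within $4c\alpha\le K$ of a slope of $\cN'$. In particular, its real part exceeds $K$.

Consider complete intersections $Y\supseteq X$, defined by forms of degrees $d_1,\dots,d_s<K$ and smooth along $X$, such that $\cN_{X/Y}$ contains $\cN'$ and $\cN_{X/Y}/\cN'$ is triangular. One example is $\bP^n$. Choose $Y$ of least dimension, and put $r=c-s$. The singular locus of $Y$ misses $X$, so it has dimension less than $c$, and the affine cone $\widehat Y$ is normal.

For $z\in\widehat Y$ and $1\le j\le K$, let $U_j(z)$ be the set of $[x]\in X$ such that $x+tz$ lies in $\widehat Y$ for all $t$ and lies in $\widehat X$ modulo $t^j$. It is locally cut out in $X$ by at most $\sum d_a+rK\le cK$ equations. So its components have dimension at least $0.9m$, and any two of them meet. Moreover, $U_1(z)$ is cut out by that many hypersurfaces, so it is nonempty. We claim that
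\begin{equation}\label{eq:contact}
U_K(z)\ne\emptyset\quad\text{for all }z\in\widehat Y.
\end{equation}

Suppose not, and let $j<K$ be maximal such that every $U_j(z)$ is nonempty. The coefficients of $t^j$ in the equations of $X$ define a section $\tau$ of $\cN_{X/Y}(-j)$ on $U_j(z)$, whose zero set is $U_{j+1}(z)$. This set is empty for general $z$. Let $\cN_{>j}\subseteq\cN_{\ge j}\subseteq\cN_{X/Y}$ be the preimages of the parts of $\cN_{X/Y}/\cN'$ with slopes $>j$ and $\ge j$. Negative line bundles have no sections on $U_j(z)$, so $\tau$ lies in $\cN_{\ge j}(-j)$. Its image in the trivial bundle $(\cN_{\ge j}/\cN_{>j})(-j)$ is a constant vector $f(z)$, because $U_j(z)$ is connected. The top Chern class of $\cN_{>j}(-j)$ is nonzero on $U_j(z)$, so $f(z)\ne0$ for general $z$.

The incidence variety of the sets $U_j(z)$ is proper and surjective over $\widehat Y$. As $\widehat Y$ is normal and the characteristic is zero, the components of $f$ are regular functions on $\widehat Y$. They are homogeneous of degree $j$. Let $g$ be a nonzero one. For $0\ne z\in\widehat X$ we have $[z]\in U_{j+1}(z)$, so $g$ vanishes on $X$. Hence for $[x]\in U_j(z)$, the polynomial $g(x+tz)$ is divisible by $t^j$, and so equals $g(z)t^j$. That is, $dg(\tau)=g(z)$.

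The map $dg\colon\cN_{X/Y}\to\cO(j)$ kills $\cN_{>j}$, by comparison of slopes. It thus induces a constant map $\cN_{\ge j}/\cN_{>j}\to\cO(j)$, which we have just seen is nonzero. So $dg$ is surjective, its kernel contains $\cN'$, and the kernel modulo $\cN'$ is triangular. Then $Y\cap V(g)$ contradicts the choice of $Y$. This proves \eqref{eq:contact}.

\medskip\noindent\emph{Step 3: every break of $\cN$ is good.}
Fix a break $k$. Put $\sigma=\sigma_k$, $G=(\bigwedge^k\cN)(-M_k)$, $\rho=k(c-k)+1$ and $B=\lfloor S_k-M_k\rfloor$. By Lemma~\ref{lem:onestep} we may assume $B\ge1$. By \eqref{eq:alpha} we have $B\le m/(125c^5)$, and so
\begin{equation}\label{eq:room}
(\rho+1)(B+1)\le\tfrac32c^2B\le K.
\end{equation}
For $0\le j\le B+1$, let $V_j(z)\subseteq U_K(z)$ be the set where $\sigma(x+tz)\equiv0\pmod{t^j}$. Jets in $X$ lift to formal arcs, so this is locally given by $\rho j$ further equations. Hence its components have dimension at least $0.9m$.

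We claim that $V_{B+1}(z)$ is empty for general $z$. Otherwise, the set of pairs $(x,z)$ with $x\ne0$ and $[x]\in V_{B+1}(z)$ has an irreducible component $\cT$ that dominates $\widehat Y$. Counting local equations in $\bC^{n+1}\times\bC^{n+1}$ gives
\begin{equation}\label{eq:lower}
\dim\cT\ge\chi-rK-\rho(B+1),\qquad\text{where }\chi=2(n+1)-\textstyle\sum(d_a+1).
\end{equation}
Let $(x,z)$ be a general point of $\cT$. A component through $x$ of the fiber over $z$ is the cone over a subvariety $V\subseteq X$ of dimension at least $0.9m$. The lines through $[z]$ that meet the singular locus of $Y$ form a family of dimension less than $c$, and each meets $X$ in a finite set. So $Y$ is smooth along the line $\ell$ joining $[x]$ and $[z]$.

Let $o_i$ be the order of vanishing along $x+tz$, truncated at $K$, of the ideal on $X$ generated by the derivatives of order at most $i$ of the components of $\sigma$. As $(x,z)$ is general, this is the least value on $\cT$. Since $\sigma\ne0$, we have $o_i=0$ for large $i$. Take the least $i$ with $o:=o_i<K$. Along $V$, the $(i-1)$-jet of $\sigma$ vanishes modulo $t^K$. So the coefficient of $t^o$ in the $i$-jet is a nonzero section of $G(-o)\otimes\Sym^i\Omega_X$ on $V$. Lemma~\ref{lem:polar}(a) and Proposition~\ref{prop:jacobi}(a) give $o+i\le B$. As $o_0>B$, we have $i\ge1$. Hence some derivative $g$ of order $i-1$ of a component of $\sigma$ has the following two properties: $g(x+tz)\equiv0\pmod{t^K}$ identically on $\cT$, and $dg\in\Omega_X$ has order $o\le B$ along our general jet.

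Extend $g$ to a function on $\widehat Y$ near $x$, and let $f_1,\dots,f_r$ be local equations of $\widehat X$ in $\widehat Y$. Let $\cM$ be the kernel of the surjection $\cO_\ell(1)^{n+1}\to\bigoplus\cO_\ell(d_a)$ given by the Jacobian matrix of $Y$; its Euler characteristic is $\chi$. The differentials $df_1,\dots,df_r,dg$ define a map
\[
\cM\longrightarrow\bigl(\bC[t]/(t^K)\bigr)^{r+1}.
\]
Since $X$ is smooth, the image has length $rK+K-o$. Let $\cK$ be the kernel. Differentiating the equations that hold on $\cT$, we see that a tangent vector $(v,w)$ to $\cT$ at $(x,z)$ gives a section $v+tw$ of $\cK$. By generic smoothness, the vectors $w$ fill $T_z\widehat Y$. So $\cK$ is generated by global sections at $[z]$. Being a vector bundle on $\bP^1$, it therefore has $H^1(\cK)=0$. Thus
\[
\dim\cT\le h^0(\cK)=\chi-rK-(K-o).
\]
With \eqref{eq:lower}, this gives $K\le B+\rho(B+1)$, contrary to \eqref{eq:room}. The claim follows.

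Fix a general $z$. By \eqref{eq:contact}, there is a largest $j\le B$ with $V_j(z)\ne\emptyset$. If $F_k$ is not a subbundle, then the zero locus of $\sigma$ has codimension at most $\rho$ and meets $U_K(z)$, so $j\ge1$. On a component $V$ of $V_j(z)$, the coefficient of $t^j$ in $\sigma$ is nowhere zero and decomposable. It defines a rank $k$ subbundle $F\subseteq\cN|_V$ with $c_1(F)=(M_k+j)h$.

It remains to see that $M_k+j=x_I$ for some $I$. Regard $h$ and the Chern classes of $F$ and $\cN|_V/F$ as $c+1$ weighted variables. They satisfy the $c$ Whitney relations and the relation $c_1(F)=(M_k+j)h$. If $M_k+j$ is not of the form $x_I$, then these relations have only the trivial common zero. They then define an Artinian complete intersection, with socle degree $k(c-k)$. This gives $h^{k(c-k)+1}=0$ on $V$, which is absurd. So $k$ is good.

By \eqref{eq:alpha}, $4c^3\alpha+1\le L/16$. Lemmas~\ref{lem:good} and~\ref{lem:faltings} now prove (b) over $\bC$.

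\medskip\noindent\emph{Step 4: codimension two, in any characteristic.}
Since $\Pic X=\bZ h$, the Serre construction gives a rank two bundle $\widetilde\cN$ on $\bP^n$ that restricts to $\cN$ and has a section with zero scheme $X$. It suffices to show that $\widetilde\cN$ splits. By \eqref{eq:alpha} and Proposition~\ref{prop:jacobi}(b),
\[
\alpha\le m/5000,\qquad(D_1-D_2)^2=(x_1-x_2)^2+2\alpha^2.
\]
If the roots were not real, they would lie within $\alpha+1$ of an integer, contrary to Lemma~\ref{lem:polya}. So they are real, say $x_1\ge x_2$, and $D_1\le x_1+\alpha$.

If $\widetilde\cN$ is semistable, then Lemma~\ref{lem:bogomolov} gives $x_1=x_2\in\bZ$ and shows that $\widetilde\cN$ splits. Otherwise the same lemma shows that its top slope $b$ is at least $x_1$. Let $\sigma$ be the corresponding section of $\widetilde\cN(-b)$. If $\sigma$ has no zero, then $\widetilde\cN$ is an extension of line bundles and splits. So suppose that it has a zero.

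Choose $[z]\notin X$ with $\sigma(z)\ne0$, and let $V_j$ be the set of $[x]\in X$ with $\sigma(x+tz)\equiv0\pmod{t^j}$. The zero locus of $\sigma$ meets $X$, so $V_1\ne\emptyset$. For $1\le j\le m/4$, the components of $V_j$ have dimension at least $m-2j\ge m/2$. On them, the coefficient of $t^j$ is a section of $\cN(-b-j)$, whose second Chern class $(x_1-b-j)(x_2-b-j)h^2$ is nonzero. So this coefficient has a zero, and by induction $V_{\lfloor m/4\rfloor}\ne\emptyset$.

As $\sigma(z)\ne0$, there is a first nonzero coefficient of $\sigma$ along any component of $V_{\lfloor m/4\rfloor}$. Proposition~\ref{prop:jacobi}(a) gives
\[
x_1+\lfloor m/4\rfloor\le b+\lfloor m/4\rfloor\le D_1\le x_1+\alpha,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $c,e\ge2$ and that $\bk$ is algebraically closed. The scheme $X$ is generically smooth and has no embedded components, so it is reduced. Put $m=\lceil N(c,e)\rceil-1$. A general linear section of dimension $m$ is smooth, with the same codimension and degree.

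It suffices to treat this section. Indeed, suppose that a general hyperplane section $X'$ of $X$ is a complete intersection of positive dimension. Then $H^1(\cI_X(t-1))\to H^1(\cI_X(t))$ is surjective for all $t$. These groups vanish for $t<0$, hence for all $t$. So the homogeneous ideal of $X$ surjects onto that of $X'$ in the hyperplane, and it has $c$ generators by Nakayama's lemma.

So let $X$ be smooth of dimension $m$. When we spread $X$ out over a finitely generated ring, the number of minimal generators of its ideal is constant on a dense open set. We may therefore assume that $\bk$ is $\bC$ or $\Fp$.

In cases (a) and (b), the inequalities \eqref{eq:standing} hold. Apply Proposition~\ref{prop:jacobi} to $\cN$. We get $D_1,D_2\ge\nu_2-\alpha\ge\nu_2/2$, and hence
\[
e\ge D_1D_2(1-1/c)^{c-2}\ge\nu_2^2/12.
\]
So $\nu_2\le4\sqrt e$. Case (a) follows from Theorem~\ref{thm:slopes}(b), and case (b) from Theorem~\ref{thm:slopes}(a).

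In case (c), replace $\bP^n$ by the span of $X$. This can only lower $c$, and we may still assume $c\ge2$. Since $m\ge9c$, Lemma~\ref{lem:codim} with $s=8$ gives $c\le8e^{1/4}$. Hence $m/c\ge2\log_2e+2$. If $c>2\log_2e$, then the same lemma with $s=\lfloor2\log_2e\rfloor+1$ gives $e\ge2^{s/2}>e$. So $c\le2\log_2e$. Therefore $m+1\ge10^4c^4e^{1/4}$, and case (a) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equations}]
We may assume $c\ge2$. In the first case, $e\le d^c$ by B\'ezout's theorem, and $\nu_1\le d$ because $\cN^\vee(d)$ is globally generated. In the second case $c_1(\cN)=dh$. Then $e\le d^c$, because $c_1^c-c_c$ is a nonnegative combination of Schur classes, and $\nu_1\le d$, because the slopes are positive with sum $d$. So \eqref{eq:standing} holds in both cases, and Theorem~\ref{thm:slopes}(b) applies.
\end{proof}

\end{document}
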